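\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\BMO}{\mathrm{BMO}}

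\title[H\"ormander kernels and UMD spaces]
{Vector-valued singular integrals in UMD spaces ---\\
{\small kernels with only H\"ormander's condition}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 42B20; Secondary 46B09, 46E40, 60G46}
\keywords{UMD spaces, H\"ormander's condition, vector-valued extensions,
$T1$ theorem, decoupling, Poisson processes, stopping times}

\begin{document}
\raggedbottom

\begin{abstract}
Let $T$ be a bounded operator on $L^2(\R^d)$ whose kernel satisfies
H\"ormander's integral condition in both variables. We prove that $T$
extends boundedly to $L^p(\R^d;X)$ for every UMD space $X$ and every
$1<p<\infty$. The kernel need not have a pointwise size bound or any
modulus of continuity, and $X$ need not be a lattice. The extension
theorem of Figiel requires a Dini condition with a logarithmic weight
depending on $X$. We show that every H\"ormander kernel with the
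integral size bound differs from a standard kernel by the kernel of an
operator which is bounded on all the spaces $L^p(\R^d;X)$. The
vector-valued $T1$ theorem is then needed only for the standard kernel.
The proof combines a scalar stopping time inequality for H\"ormander
kernels with an estimate for Poisson sums of martingale increments.

For convolution operators, we obtain the Benedek--Calder\'on--Panzone
criterion in every UMD space under its original scalar hypotheses.
\end{abstract}

\maketitle

\section{Introduction and statement of the result}

Let $T$ be a singular integral operator which is bounded on
$L^2(\R^d)$, and let $X$ be a Banach space. The extension problem asks
whether $T\otimes I_X$ is bounded on $L^p(\R^d;X)$ for $1<p<\infty$.
For scalar functions, the passage from $L^2$ to $L^p$ requires only the
integral condition of H\"ormander \cite{Hormander}. Benedek, Calder\'on
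and Panzone \cite{BCP} observed that the same condition carries an
$X$-valued estimate from one exponent to the others. Their argument
needs an $X$-valued estimate to start from. Fubini's theorem supplies
one when $X$ is a Lebesgue space, but not in general.

Burkholder \cite{Burkholder} and Bourgain \cite{BourgainUMD} proved that
the Hilbert transform extends exactly when martingale differences are
unconditional in $L^p(X)$, that is, when $X$ is a UMD space. Figiel
\cite{Figiel} extended the $T1$ theorem of David and Journ\'e
\cite{DavidJourne} to these spaces. In particular, every $L^2$-bounded
operator with a H\"older-continuous kernel extends to every UMD space.

The regularity used in this theory is considerably stronger than
H\"ormander's condition. Suppose that $X$ has type $r$ and cotype $q$.
Figiel's theorem, in the form given by Airta, Martikainen and Vuorinen
\cite{AMV}, assumes that the kernel has a modulus of continuity
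$\vartheta$ with
\begin{equation}\label{eq:logDini}
 \int_0^1\vartheta(t)\Bigl(1+\log\frac1t\Bigr)^{\alpha}\,\frac{dt}t<\infty,
 \qquad \alpha=\frac1{\min\{r,q'\}}\geq\frac12.
\end{equation}
For convolution kernels, which may be operator-valued, Hyt\"onen and
Weis \cite{HytonenWeis} use an integral condition of H\"ormander type,
again with a logarithmic weight. The logarithms come from estimates for
translations at many scales \cite{BourgainSIO,Figiel}.

In the scalar $T1$ theorem, the exponent $\alpha=1/2$ was obtained in
\cite{DYY}; see also \cite{GrauHytonen} and the questions in
\cite[Section~4]{LernerOmbrosi}. K.~Li \cite{KLi} has recently reached
$\alpha=0$. A scalar $T1$ theorem, however, gives no information about
the extension problem, in which $L^2$-boundedness is the hypothesis.

We solve the extension problem under H\"ormander's condition alone. We
know of no earlier result that does this for all UMD spaces.

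The plan of the proof has a parallel in the two-weight theorem of J.~Li,
Shen, Sawyer and Wick for Riesz transforms on $C^{1,\mathrm{Dini}}$
curves \cite{LSSW}. They meet a kernel which is too rough for the
available $T1$ theorem, and they do not try to improve that theorem.
They compare the rough kernel with a smooth one, bound the error without
any testing hypothesis, and move the testing conditions across the
comparison. The $T1$ theorem is used only for the smooth kernel.
Reductions modulo a bounded error also appear in the work of Auscher and
Yang \cite{AuscherYang} and in \cite{KLi}. In \cite{LSSW}, the Dini
condition makes the norms of the errors summable over the scales. A
H\"ormander kernel has no such decay, and most of our work goes into
replacing this summation.

The precise definitions follow. All pairings are bilinear, and $T^t$ is
the transpose of $T$. A continuous linear map
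$T:C_c^\infty(\R^d)\to\mathcal D'(\R^d)$ has kernel $K$ if $K$ is a
scalar function, locally integrable off the diagonal, and
$\langle Tf,g\rangle=\iint K(x,y)f(y)g(x)\,dy\,dx$ whenever $f$ and $g$
have disjoint supports.

\begin{definition}\label{def:kernel}
We call $K$ a H\"ormander kernel if, for some $A$ and almost every pair
$(x,x')$,
\begin{equation}\label{eq:H}
 \int_{|x-y|\geq2|x-x'|}
 \bigl(|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\bigr)\,dy\leq A.
\end{equation}
The least $A$ is denoted by $[K]_H$. We call $L$ a standard kernel with
constant $A$ if $|L(x,y)|\leq A|x-y|^{-d}$ and
\[
 |L(x,y)-L(x',y)|+|L(y,x)-L(y,x')|\leq A\frac{|x-x'|}{|x-y|^{d+1}},
 \qquad |x-y|\geq2|x-x'|.
\]
\end{definition}

The weak boundedness constant $\|T\|_{\mathrm{WB}}$ is the supremum of
$r^{-d}|\langle Tf,g\rangle|$ over $r>0$ and test functions $f,g$ which
are supported in a common ball of radius $r$, are bounded by $1$, and
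have gradients bounded by $1/r$. If $g$ is a test function with integral
zero, and $\chi\in C_c^\infty$ equals one near its support, then
\[
 \langle T1,g\rangle:=\langle T\chi,g\rangle
 +\int(1-\chi(y))\Bigl(\int K(x,y)g(x)\,dx\Bigr)dy.
\]
The outer integral converges by \eqref{eq:H}.

\begin{theorem}\label{thm:main}
Let $T$ have a H\"ormander kernel $K$. Let $X\neq\{0\}$ be a UMD space,
and let $1<p<\infty$. The following are equivalent:
\begin{enumerate}
\item $T\otimes I_X$ extends to a bounded operator on $L^p(\R^d;X)$;
\item $T$ extends to a bounded operator on $L^2(\R^d)$;
\item $\|T\|_{\mathrm{WB}}<\infty$ and $T1,T^t1\in\BMO$.
\end{enumerate}
Moreover,
\begin{equation}\label{eq:main}
 \begin{split}
 \|T\|_{L^p(X)\to L^p(X)}+[K]_H
 &\approx\|T\|_{L^2\to L^2}+[K]_H\\
 &\approx\|T\|_{\mathrm{WB}}+\|T1\|_{\BMO}+\|T^t1\|_{\BMO}+[K]_H,
 \end{split}
\end{equation}
with constants depending only on $d$, $p$, and $X$.
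\end{theorem}

The subject of this paper is the implication from (2) to (1). Condition
(3) is included because the same proof covers it. The class of spaces
cannot be enlarged, by \cite{BourgainUMD}. We do not track the
dependence of the constants on $X$.

Theorem~\ref{thm:main} is deduced from a comparison theorem which
involves only the kernel.

\begin{theorem}\label{thm:comparison}
Suppose that $K$ satisfies \eqref{eq:H} and, for every $r>0$ and almost
every $x$,
\begin{equation}\label{eq:size}
 \int_{r\leq|x-y|\leq2r}\bigl(|K(x,y)|+|K(y,x)|\bigr)\,dy\leq A.
\end{equation}
Then there are a standard kernel $L$ with constant $C_dA$ and a bounded
operator $S$ on $L^2(\R^d)$ with kernel $K-L$ such that
\[
 \|S\|_{L^p(X)\to L^p(X)}\leq C_{d,p,X}A
\]
for every UMD space $X$ and every $1<p<\infty$.
\end{theorem}

\medskip
\noindent
\textit{Outline of the proof.}
We describe the argument in four parts.

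\smallskip
\noindent
\textit{1. A scalar inequality.}
Let $\phi(a,b)$ be an adapted, increasing function of a time interval in
the dyadic filtration. Suppose that its sums along sequences of stopping
times have bounded expectation. We show that the oscillations of a
H\"ormander kernel, measured when $\phi$ is about to pass $2^j$, are
summable against $2^j$. The difficulty is that the supremum in
\eqref{eq:H} lies outside the sum over scales. We overcome it with a
minimax quantity which is both adapted and monotone.

\smallskip
\noindent
\textit{2. Poisson sums.}
We sample increments of an $X$-valued martingale by a Poisson process,
using many sequences of stopping times at once. When the intensity is
small, finite cotype allows us to discard the samples that overlap. The
remaining samples belong to one sequence of stopping times, and
decoupling applies to them.

\smallskip
\noindent
\textit{3. Scalar majorants.}
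Fix $f\in L^p(X)$ and $g\in L^{p'}(X^*)$. Linear programming duality
turns the Poisson estimate into one scalar function $\phi$ which
controls the pairings of increments of $f$ and $g$ from a common cube.
The scalar inequality then bounds a dyadic model of $S$.

\smallskip
\noindent
\textit{4. The standard kernel.}
The part of the kernel left over from the dyadic model is piecewise
constant. Its average over translations of the grid is a standard
kernel, to which the theorems of David--Journ\'e and Figiel apply.

\smallskip
Section~\ref{sec:2} collects two facts about stopping times, and
Section~\ref{sec:3} proves the scalar inequality. Poisson sums are
treated in Section~\ref{sec:4}, and the majorants are constructed in
Section~\ref{sec:5}. Theorems~\ref{thm:comparison} and~\ref{thm:main}
are proved in Sections~\ref{sec:6} and~\ref{sec:7}.
Section~\ref{sec:8} concerns convolution operators and contains an
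example with no modulus of continuity.

\section{Stopping time estimates}\label{sec:2}

In Sections~\ref{sec:2}--\ref{sec:5}, $\Omega\subset\R^d$ is a cube with
normalized Lebesgue measure $\PP$, and $n$ is a positive integer. No
constant depends on $n$. Times are integers in $[0,n]$. We write
$Q_t(x)$ for the dyadic subcube of generation $t$ containing $x$,
$\cF_t$ for the $\sigma$-algebra generated by these cubes, and
$f_t=\E_tf=\E(f\mid\cF_t)$. The average of $f$ on a cube $Q$ is $f_Q$.
All functions on $\Omega$ are $\cF_n$-measurable.

A \emph{chain} is a finite sequence of stopping times
$\tau_0\leq\tau_1\leq\cdots$. A \emph{selection} for this chain is a
sequence $(s_i)$ such that $\tau_{i-1}\leq s_i\leq\tau_i$ and $s_i$ is
$\cF_{\tau_i}$-measurable. The $s_i$ need not be stopping times.

\begin{lemma}\label{lem:tail}
Let $(s_i)$ be a selection, and put $w_{i,u}=\PP(s_i=u\mid\cF_u)$. Then
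$w_{i,u}=0$ unless $\tau_{i-1}\leq u\leq\tau_i$. For each $i$ and $u$,
there is a partition of $\Omega$ into sets
$E_{i,u}^j\in\cF_{\tau_i}$, $j\geq0$, such that
\begin{equation}\label{eq:tail}
 \PP(E_{i,u}^j\mid\cF_u)\leq2^{-j},
 \qquad
 \sum_uw_{i,u}\one_{E_{i,u}^j}\leq4.
\end{equation}
\end{lemma}

\begin{proof}
The event $\{\tau_{i-1}\leq u\leq\tau_i\}$ belongs to $\cF_u$. This
gives the first assertion, and shows that each $w_{i,u}$ is
$\cF_{\tau_i}$-measurable. Put $a_u=\sum_{v>u}w_{i,v}$ and
$E_{i,u}^j=\{3j\leq a_u<3j+3\}$.

For any stopping time $\rho$, we have $\E_\rho a_\rho\leq1$, and so
$\PP(a_\rho\geq2\mid\cF_\rho)\leq1/2$. Start at $u$, and stop each time
the sum of the $w_{i,v}$ since the previous stop reaches $2$. Each step
adds less than $3$. Hence $a_u\geq3j$ forces $j$ stops, which has
conditional probability at most $2^{-j}$.

At a given point, the times $u$ with $3j\leq a_u<3j+3$ form an interval
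$[u',u'']$, possibly empty. Their total weight is
$w_{i,u'}+a_{u'}-a_{u''}\leq4$.
\end{proof}

\begin{definition}\label{def:gauge}
A \emph{gauge} is a family of nonnegative $\cF_b$-measurable functions
$\phi(a,b)$, $0\leq a\leq b\leq n$, such that $\phi(a,a)=0$ and
$\phi(a',b')\leq\phi(a,b)$ when $[a',b']\subset[a,b]$. Put
\[
 \|\phi\|_*:=\sup\E\sum_i\phi(\tau_{i-1},\tau_i),
\]
where the supremum is over all chains. A gauge is \emph{regular} if
$\phi(a,b)$ is $\cF_{b-1}$-measurable for $a<b$, and
$\phi(a,b)^2+\phi(b,c)^2\leq\phi(a,c)^2$ for $a\leq b\leq c$.
\end{definition}

The second half of the next proof adapts the stopping times used for
L\'epingle's inequality in \cite{ZorinKranich}.

\begin{lemma}\label{lem:regular}
For every gauge $\phi_0$, there is a regular gauge $\phi\geq\phi_0$ with
$\|\phi\|_*\leq2^{d+2}\|\phi_0\|_*$.
\end{lemma}

\begin{proof}
For $a<b$, put
\[
 \phi_1(a,b)(x)=\max_{a<t\leq b}\ \max_{x'\in Q_{t-1}(x)}\phi_0(a,t)(x').
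\]
This defines a gauge $\phi_1\geq\phi_0$, and $\phi_1(a,b)$ is
$\cF_{b-1}$-measurable. If $\phi_1(\tau_{i-1},\tau_i)(x)>\lambda$, then
some cube containing $x$ has a child on which
$\phi_0(\tau_{i-1},\tau_i)>\lambda$. The weak type inequality for the
dyadic maximal function gives
\[
 \PP\{\phi_1(\tau_{i-1},\tau_i)>\lambda\}
 \leq2^d\,\PP\{\phi_0(\tau_{i-1},\tau_i)>\lambda\}.
\]
Thus $\|\phi_1\|_*\leq2^d\|\phi_0\|_*$.

Let $\phi(a,b)^2$ be the maximum of $\sum_l\phi_1(a_{l-1},a_l)^2$ over
all partitions of $[a,b]$. This is a regular gauge, and
$\phi\geq\phi_1$. Fix a chain, and write $[a,b]=[\tau_{i-1},\tau_i]$ and
$M_t=\phi_1(a,t)$. For $m\geq1$, let $\rho_0=a$, and let $\rho_l$ be the
first $t\in(\rho_{l-1},b]$ with $\phi_1(\rho_{l-1},t)>2^{-m}M_t$. If
there is none, let $\rho_l=b$. Put
$\Sigma_{i,m}=\sum_l\phi_1(\rho_{l-1},\rho_l)$. These stopping times
refine the chain, so $\E\sum_i\Sigma_{i,m}\leq\|\phi_1\|_*$.

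Consider the pieces $[s,t]$ of a partition of $[a,b]$ for which
$\phi_1(s,t)>0$. Along the pieces with $M_t>2M_s$, the numbers $M_t$ at
least double. Their contribution to $\sum\phi_1(s,t)^2$ is at most
$2M_b^2$. For any other piece, choose $m\geq1$ with
$2^{-m}M_t<\phi_1(s,t)\leq2^{1-m}M_t$, and then choose $l$ with
$\rho_{l-1}\leq s<\rho_l$. The stopping rule gives $\rho_l\in(s,t]$ and
\[
 \phi_1(\rho_{l-1},\rho_l)>2^{-m}M_s\geq\tfrac14\phi_1(s,t).
\]
Different pieces with the same $m$ give different $l$. Therefore
\[
 \phi(a,b)^2\leq2M_b^2+8M_b\sum_m2^{-m}\Sigma_{i,m}
 \leq\Bigl(2M_b+2\sum_m2^{-m}\Sigma_{i,m}\Bigr)^2.
\]
Take square roots, sum in $i$, and integrate. We obtain
$\|\phi\|_*\leq4\|\phi_1\|_*$.
\end{proof}

\section{H\"ormander's condition along a filtration}\label{sec:3}

Let $Y$ be a finite-dimensional normed space. Let
$k_1,\dots,k_n:\Omega\to Y$ be functions, not necessarily adapted, such
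that
\begin{equation}\label{eq:pathH}
 \sum_{1\leq s\leq v}\|k_s-\E_vk_s\|\leq1
 \quad\text{on }\Omega,\qquad 1\leq v\leq n.
\end{equation}
In the application, $k_s(x)$ is the part of $K(x,\cdot)$ at the scale of
$Q_s(x)$, and $Y$ is a subspace of $L^1$. For a regular gauge $\phi$,
put
\begin{equation}\label{eq:sigma}
 \sigma(s,j)=\max\{t\in[s,n]:\phi(s,t)\leq2^j\},\qquad j\in\Z.
\end{equation}
This is a stopping time, since $\phi(s,t+1)$ is $\cF_t$-measurable. It
is nondecreasing in $s$ and in $j$.

\begin{proposition}\label{prop:scalar}
There is an absolute constant $C$ such that
\[
 \sum_{j\in\Z}2^j\sum_{s=1}^n\E\|k_s-\E_{\sigma(s,j)}k_s\|
 \leq C\|\phi\|_*.
\]
\end{proposition}

The sums in \eqref{eq:pathH} depend on the whole future. We replace them
by
\begin{equation}\label{eq:W}
 W(a,b)=\min_{z\in Y^n}\ \max_{a\leq v\leq b}\
 \sum_{a<s\leq v}\|\E_vk_s-z_s\|,
\end{equation}
where the minimum is taken separately at each point of $\Omega$. This is
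a gauge. The choice $z_s=k_s(x)$ shows that $W\leq1$. Fix an
$\cF_b$-measurable minimizer $z^{a,b}$.

\begin{lemma}\label{lem:stability}
Let $a\leq a'\leq b'\leq b$, and put $\Delta=W(a,b)-W(a',b')$. At each
point of $\Omega$,
\begin{align}
 \sum_{a<s\leq a'}\|z_s^{a,b'}-z_s^{a,b}\|&\leq2\Delta,
 \label{eq:stab1}\\
 \min_{a'\leq v\leq b'}\ \sum_{a<s\leq a'}\|\E_vk_s-z_s^{a,b}\|&\leq\Delta.
 \label{eq:stab2}
\end{align}
\end{lemma}

\begin{proof}
Put $z=z^{a,b}$, and let $z'$ be either $z^{a,b'}$ or $z$. Use
$(z+z')/2$ as a competitor in the definition of $W(a',b')$. By
convexity, there is $v\in[a',b']$ such that
\[
 \sum_{a'<s\leq v}\bigl(\|\E_vk_s-z_s\|+\|\E_vk_s-z_s'\|\bigr)
 \geq2W(a',b').
\]
The same sum over $a<s\leq v$ is at most $2W(a,b)$. Hence the sum over
$a<s\leq a'$ is at most $2\Delta$. The first choice of $z'$ gives
\eqref{eq:stab1}, and the second gives \eqref{eq:stab2}.
\end{proof}

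Fix $j$, write $\sigma_s=\sigma(s,j)$, and put $N=4^5$. Define stopping
times by $u_0=0$ and
\[
 u_i=\sigma_{u_{i-1}+1}\quad\text{if }u_{i-1}<n,
 \qquad u_i=n\quad\text{otherwise}.
\]
They increase strictly until they reach $n$. The sets
$G_i=(u_{i-1},u_i]$ partition $\{1,\dots,n\}$, and
\begin{equation}\label{eq:between}
 u_i\leq\sigma_s\leq u_{i+1},\qquad s\in G_i.
\end{equation}
Call an interval $[a',b']$ \emph{heavy} if $b'<n$ and
$\phi(a',b'+1)>2^j$. Thus $[s,\sigma_s]$ is heavy when $\sigma_s<n$, and
$[u_{i-1},u_i]$ is heavy when $u_i<n$.

If $u_{i+N+1}<n$, let $m_{i,j}$ be the minimum of
\[
 \max\{W(a',v),W(v,b')\}
\]
over all heavy $[a',b']\subset[u_{i-1},u_{i+N+1}]$ and all
$v\in[a',b']$. Define
\[
 \delta_{i,j}=
 \begin{cases}
 W(u_{i-1},u_{i+N+1})-m_{i,j},&u_{i+N+1}<n,\\
 1,&u_i<n=u_{i+N+1},\\
 0,&u_i=n.
 \end{cases}
\]
These numbers are nonnegative.

\begin{lemma}\label{lem:count}
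We have $\E\sum_{j\in\Z}\sum_{i\geq1}2^j\delta_{i,j}\leq C\|\phi\|_*$.
\end{lemma}

\begin{proof}
For each $j$, the second case occurs for at most $N+1$ indices, and only
if $2^j<\phi(0,n)$. These terms contribute at most $2(N+1)\phi(0,n)$.

In the first case, $\delta_{i,j}$ is the measure of the set of
$\ell\in[0,1]$ such that
\begin{equation}\label{eq:level}
 m_{i,j}\leq\ell<W(u_{i-1},u_{i+N+1}).
\end{equation}
Fix $\ell$. Let $\theta_0=0$, and let $\theta_l$ be the first
$t>\theta_{l-1}$ with $W(\theta_{l-1},t)>\ell$, or $n$ if there is none.
These stopping times do not depend on $j$. An interval on which
$W>\ell$ contains one of them. A subinterval of $[0,n-1]$ on which
$W\leq\ell$ contains at most one.

Suppose that \eqref{eq:level} holds. By the first inequality, there is a
heavy $[a',b']\subset[u_{i-1},u_{i+N+1}]$ containing at most two of the
times $\theta_l$. Choose $l$ with $\theta_l\leq a'<\theta_{l+1}$. Then
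$b'<\theta_{l+3}$, and hence
\[
 2^j<\phi(a',b'+1)\leq\phi(\theta_l,\theta_{l+3}).
\]
By the second inequality, $[u_{i-1},u_{i+N+1}]$ contains one of the
stopping times. Since it also contains $a'$, it contains $\theta_l$ or
$\theta_{l+1}$. For fixed $j$ and $l$, this leaves at most $2(N+3)$
values of $i$. Summing the geometric series in $j$, we find
\[
 \sum_{(i,j):\,\eqref{eq:level}\text{ holds}}2^j
 \leq4(N+3)\sum_l\phi(\theta_l,\theta_{l+3}).
\]
Split $l$ into its three residue classes. The last sum then has
expectation at most $3\|\phi\|_*$. Integration in $\ell$ finishes the
proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:scalar}]
Put $\cV_j=\sum_s\E\|k_s-\E_{\sigma(s,j)}k_s\|$. We shall prove
\begin{equation}\label{eq:recursion}
 \cV_j\leq20\,\E\sum_i\delta_{i,j}+12\,\cV_{j+5}.
\end{equation}
Since $\cV_j\leq n$, and $\cV_j=0$ for large $j$, the sum
$\sum_j2^j\cV_j$ is finite. After multiplying \eqref{eq:recursion} by
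$2^j$ and summing, we may absorb the last term, because $12<2^5$.
Lemma~\ref{lem:count} then gives the proposition.

Fix $j$ and $i$, and abbreviate
\[
 a=u_{i-1},\qquad u=u_i,\qquad \rho=u_{i+N},\qquad b=u_{i+N+1},
 \qquad\delta=\delta_{i,j}.
\]
We choose an approximation $y_s$ to $k_s$ for $s\in G_i$. If $u=n$, put
$y_s=k_s$. Otherwise, let $s^*$ be the first $s\in G_i$ for which
$W(u,\sigma_s)\geq W(s,u)$. The time $s=u$ has this property. Put
\[
 y_s=z_s^{a,u}\quad(a<s<s^*),
 \qquad
 y_s=z_s^{a,\sigma_{s^*}}\quad(s^*\leq s\leq u).
\]
At time $\sigma_s$, the values of $i$, $a$, and $u$ are known, by
\eqref{eq:between}. Since $\sigma_{s'}\leq\sigma_s$ for $s'\leq s$, it
is also known whether $s^*\leq s$, and in that case the value of $s^*$
is known. Hence $y_s$ is $\cF_{\sigma_s}$-measurable. Consequently,
\begin{equation}\label{eq:best}
 \cV_j\leq2\sum_s\E\|k_s-y_s\|.
\end{equation}

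We claim that
\begin{equation}\label{eq:visit}
 \min_{\rho\leq v\leq n}\ \sum_{s\in G_i}\|y_s-\E_vk_s\|\leq5\delta.
\end{equation}
If $u=n$, take $v=n$. If $u<n=b$, take $v=n$ again. In this case
\eqref{eq:W} gives $\sum_{G_i}\|y_s-\E_uk_s\|\leq2$, while
\eqref{eq:pathH} gives $\sum_{G_i}\|\E_uk_s-k_s\|\leq1$.

Suppose that $b<n$. For $s\in G_i$, the interval $[s,\sigma_s]$ is
heavy, lies in $[a,b]$, and contains $u$. Thus
$\max\{W(s,u),W(u,\sigma_s)\}\geq m_{i,j}$. By the choice of $s^*$, we
have $W(u,\sigma_{s^*})\geq m_{i,j}$. If $s^*-1\in G_i$, we also have
$W(s^*-1,u)\geq m_{i,j}$. Apply \eqref{eq:stab1} with
$[a',b']=[u,\sigma_{s^*}]$ and, if needed, with $[a',b']=[s^*-1,u]$. It
follows that
\[
 \sum_{s\in G_i}\|y_s-z_s^{a,b}\|\leq4\delta.
\]
The interval $[\rho,b]$ is heavy, so $W(\rho,b)\geq m_{i,j}$. Now
\eqref{eq:stab2}, with $[a',b']=[\rho,b]$, proves \eqref{eq:visit}.

The minimizing time in \eqref{eq:visit} need not be a stopping time. To
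remove it, put
\[
 D_i=\sum_{s\in G_i}\|y_s-\E_\rho k_s\|,
 \qquad
 H_i=\sum_{s\in G_i}\|k_s-\E_\rho k_s\|.
\]
By \eqref{eq:visit} and Jensen's inequality,
$D_i\leq5\delta+\max_{v\geq\rho}\E_vH_i$. By Doob's weak type
inequality, the maximum is at most $2\E_\rho H_i$ on at least half of
each atom of $\cF_\rho$. Since $D_i$ is constant on these atoms,
\[
 D_i\leq10\,\E_\rho\delta+2\,\E_\rho H_i.
\]
Together with \eqref{eq:best}, this gives
\[
 \cV_j\leq2\sum_i\E(D_i+H_i)
 \leq20\,\E\sum_i\delta_{i,j}+6\sum_i\E H_i.
\]

Finally, let $s\in G_i$. If $\rho<n$, the superadditivity of $\phi^2$
gives
\[
 \phi(s,\rho+1)^2\geq\sum_{l=i+1}^{i+N}\phi(u_{l-1}+1,u_l+1)^2
 >N4^j=4^{j+5}.
\]
Thus $\sigma(s,j+5)\leq\rho$, and this also holds when $\rho=n$. For
fixed $s$, the time which equals $u_{i+N}$ on $\{s\in G_i\}$ is a
stopping time. For any two stopping times $\sigma\leq\rho$, we have
$\E\|k_s-\E_\rho k_s\|\leq2\E\|k_s-\E_\sigma k_s\|$. Therefore
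$\sum_i\E H_i\leq2\cV_{j+5}$, and \eqref{eq:recursion} follows.
\end{proof}

\section{Poisson sums in UMD spaces}\label{sec:4}

Fix a UMD space $X$ and $1<p<\infty$. From now on, constants may depend
on $d$, $p$, and $X$. The letter $\eps$ denotes independent random
signs. The norm $\|\cdot\|_p$ is taken in all variables that have not
been fixed.

We use the following results from \cite[Chapter~4]{HNVW1}. The dual
$X^*$ is a UMD space. There is $q\in(\max\{p,2\},\infty)$ such that the
spaces $L^p(X)$ have type $q'$ and cotype smaller than $q$, uniformly in
the underlying measure. The Bourgain--Stein inequality states that
\begin{equation}\label{eq:Stein}
 \Bigl\|\sum_u\eps_u\E_uh_u\Bigr\|_p\leq C\Bigl\|\sum_u\eps_uh_u\Bigr\|_p.
\end{equation}
We also use the decoupling theorem of Hitczenko and McConnell; see
\cite{McConnell} and \cite[Section~4.4]{HNVW1}. Let $(e_i)$ be
$X$-valued martingale differences for a filtration $(\cG_i)$. Suppose
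that, given all the $\cG_i$, the variables $\widetilde e_i$ are
independent with laws $\Law(e_i\mid\cG_{i-1})$. Then
$\|\sum e_i\|_p\approx\|\sum\widetilde e_i\|_p$. This theorem was
applied to vector-valued singular integrals by Hyt\"onen
\cite{HytonenTb}.

\subsection{The Poisson norm}

The tools in this subsection are essentially known; compare
\cite{HytonenVeraar} for the first lemma and \cite{Yaroslavtsev} for the
last. We prove the forms that we need.

\begin{lemma}\label{lem:cotype}
Let $v_1,\dots,v_M\in X$. Let $\zeta_1,\dots,\zeta_M$ be scalar random
variables, independent of the signs but not necessarily of each other.
Then
\[
 \Bigl\|\sum_l\eps_l\zeta_lv_l\Bigr\|_p
 \leq C\max_l\|\zeta_l\|_q\,\Bigl\|\sum_l\eps_lv_l\Bigr\|_p.
\]
\end{lemma}

\begin{proof}
Define $U:\ell_M^\infty\to L^p(X)$ by $Ua=\sum\eps_la_lv_l$. By the
contraction principle, $\|U\|\leq2\|\sum\eps_lv_l\|_p$. The target has
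cotype smaller than $q$, so the $q$-summing norm of $U$ is at most
$C\|U\|$ by Maurey's theorem \cite[Theorem~11.14]{DJT}. Pietsch's
theorem \cite[Chapter~2]{DJT} gives a probability vector $(m_l)$ with
$\|Ua\|^q\leq C\|U\|^q\sum_lm_l|a_l|^q$. Put $a=\zeta$, integrate, and
use $p\leq q$.
\end{proof}

Let $m$ be a finite measure on a finite set $Z$, and let $V:Z\to X$. Let
$\Xi$ be a Poisson process on $Z$ with intensity $m$. Give each of its
points, counted with multiplicity, an independent sign, and put
\[
 \cP(V;m)=\Bigl\|\sum_{\xi\in\Xi}\eps_\xi V(\xi)\Bigr\|_p.
\]
This is a seminorm in $V$. It depends only on the image measure
$\nu=V_\#m$, and we also denote it by $\cP(\nu)$. Mass at the zero
vector has no effect, and is ignored in comparisons of measures on $X$.
By superposition and symmetry, $\cP(\nu)$ is increasing and subadditive
in $\nu$.

\begin{lemma}\label{lem:scaling}
We have
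\begin{equation}\label{eq:scaling}
 \cP(\lambda\nu)\leq C\max\{\lambda^{1/q},\lambda^{1/q'}\}\,\cP(\nu),
 \qquad\lambda>0.
\end{equation}
If $B$ is a positive operator on functions on $(Z,m)$, with
$B1\leq\alpha$ and $B^t1\leq4$ for some $0<\alpha\leq1$, then
\begin{equation}\label{eq:Schur}
 \cP(BV;m)\leq C\alpha^{1/q}\,\cP(V;m).
\end{equation}
\end{lemma}

\begin{proof}
For $\lambda\leq1$, keep each point with probability $\lambda$ and apply
Lemma~\ref{lem:cotype}. For $\lambda\geq1$, superpose
$\lceil\lambda\rceil$ independent processes and use the type of
$L^p(X)$. This proves \eqref{eq:scaling}.

Write $BV(z)=\int B(z,z')V(z')\,dm(z')$. Move each point $z$ of $\Xi$,
independently, according to the subprobability
$\alpha^{-1}B(z,z')\,dm(z')$, and delete it with the remaining
probability. The new process is Poisson, with intensity at most
$4m/\alpha$. Jensen's inequality gives
$\cP(BV;m)\leq\alpha\,\cP(V;4m/\alpha)$. Now use \eqref{eq:scaling}.
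\end{proof}

\begin{lemma}\label{lem:decoupling}
Let $(V_i)$ be a finite sequence of simple $X$-valued functions, adapted
to a filtration $(\cG_i)$ on any probability space. Then
\[
 \Bigl\|\sum_i\eps_iV_i\Bigr\|_p\approx
 \Bigl\|\cP\Bigl(\sum_i\Law(V_i\mid\cG_{i-1})\Bigr)\Bigr\|_p.
\]
\end{lemma}

\begin{proof}
By decoupling for the martingale differences $\eps_iV_i$, it suffices to
treat independent $V_i$ with their unconditional laws. The Poisson sum
is then $\sum_i\sum_{l\leq N_i}\eps_{i,l}V_{i,l}$, where the $N_i$ are
independent Poisson variables of mean one and the $V_{i,l}$ are
independent copies of $V_i$. Keeping only $l=1$ and averaging over the
$N_i$ bounds its norm from below by $(1-e^{-1})\|\sum\eps_iV_i\|_p$. By
Lemma~\ref{lem:cotype}, the terms with a fixed $l$ have norm at most
$C\,\PP(N_1\geq l)^{1/q}\|\sum\eps_iV_i\|_p$. These bounds are summable
in $l$.
\end{proof}

\subsection{Selected increments}

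\begin{lemma}\label{lem:selection}
If $(t_i)$ and $(t_i')$ are selections for the same chain, then every
$f:\Omega\to X$ satisfies
\[
 \Bigl\|\sum_i\eps_i(f_{t_i}-f_{t_i'})\Bigr\|_p\leq C\|f\|_p.
\]
\end{lemma}

\begin{proof}
By the triangle inequality, we may take $t_i'=\tau_{i-1}$. Put
$e_i=f_{\tau_i}-f_{\tau_{i-1}}$, and apply Lemma~\ref{lem:tail} to
$(t_i)$. Then
\[
 f_{t_i}-f_{\tau_{i-1}}=\sum_{j\geq0}B_i^je_i,
 \qquad
 B_i^jh:=\sum_u\one_{\{t_i=u\}}\E_u\bigl(\one_{E_{i,u}^j}h\bigr).
\]
The positive operator $B_i^j$ acts separately on each atom of
$\cF_{\tau_{i-1}}$. By \eqref{eq:tail}, $B_i^j1\leq2^{-j}$ and
$(B_i^j)^t1\leq4$.

Fix $x$. Let $Z$ be the disjoint union over $i$ of the atoms of
$\cF_{\tau_{i-1}}$ containing $x$, each with normalized measure. Apply
\eqref{eq:Schur} to $\bigoplus_iB_i^j$, and sum in $j$. At $x$, we
obtain
\[
 \cP\Bigl(\sum_i\Law(f_{t_i}-f_{\tau_{i-1}}\mid\cF_{\tau_{i-1}})\Bigr)
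 \leq C\,\cP\Bigl(\sum_i\Law(e_i\mid\cF_{\tau_{i-1}})\Bigr).
\]
Use Lemma~\ref{lem:decoupling} on both sides. The UMD property gives
$\|\sum\eps_ie_i\|_p\leq C\|f\|_p$.
\end{proof}

We need a version for a mixture of chains. It does not follow by
averaging, because $\cP(\nu)$ is not convex in $\nu$. The removal of
overlapping samples in the proof resembles contention resolution in
combinatorial optimization \cite{CVZ}.

\begin{proposition}\label{prop:mixture}
Let $(\lambda_c)$ be a finite probability vector. For each $c$, let
$(\tau_i^c)$ be a chain with selections $(s_i^c)$, $(t_i^c)$, and
$(r_i^c)$. For $f:\Omega\to X$, put $V_i^c=f_{t_i^c}-f_{r_i^c}$, and
define a random measure on $X$ by
\begin{equation}\label{eq:nu}
 \nu=\sum_c\lambda_c\sum_i\sum_u
 \PP\bigl(s_i^c=u,\ V_i^c\in\cdot\bigm|\cF_u\bigr).
\end{equation}
Then $\|\cP(\nu)\|_{L^p(\Omega)}\leq C\|f\|_p$.
\end{proposition}

\begin{proof}
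Let $E_{i,u}^{c,j}$ be the sets given by Lemma~\ref{lem:tail} for
$(s_i^c)$. For $j\geq0$, put
\[
 \kappa_i^{c,j}=\frac14\sum_u\one_{E_{i,u}^{c,j}}\,
 \PP\bigl(s_i^c=u,\ V_i^c\in\cdot\bigm|\cF_u\bigr),
 \qquad
 \nu_j=\sum_c\lambda_c\sum_i\kappa_i^{c,j}.
\]
Then $\nu=4\sum_j\nu_j$. By Lemma~\ref{lem:tail}, $\kappa_i^{c,j}$ is an
$\cF_{\tau_i^c}$-measurable subprobability. Conditioning its $u$-th term
first on $\cF_u$, we find
\begin{equation}\label{eq:kappa}
 \E_{\tau_{i-1}^c}\kappa_i^{c,j}
 \leq2^{-j}\Law(V_i^c\mid\cF_{\tau_{i-1}^c}).
\end{equation}
Complete $\kappa_i^{c,j}$ to a probability by adding mass at zero. By
subadditivity and \eqref{eq:scaling}, it suffices to prove
\begin{equation}\label{eq:onej}
 \|\cP(\lambda\nu_j)\|_{L^p(\Omega)}\leq C2^{-j/q}\|f\|_p
\end{equation}
for one $\lambda>0$ depending only on $p$ and $X$.

Let $\Xi$ be a Poisson process on the finite set of labels $(c,i)$, with
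intensity $\lambda\lambda_c$ at $(c,i)$. It is independent of
$x\in\Omega$. Given $x$ and $\Xi$, attach to each point $\xi$ with label
$(c,i)$ an independent vector $Y_\xi$ with law $\kappa_i^{c,j}(x)$, and
the interval
\[
 J_\xi=[\tau_{i-1}^c(x),\tau_i^c(x)).
\]
If $J_\xi$ is empty, then $Y_\xi=0$, and we disregard $\xi$. Call $\xi$
\emph{blocked} if the left endpoint of $J_\xi$ lies in $J_{\xi'}$ for
another point $\xi'$. Otherwise call it \emph{free}. The intervals of
the free points are pairwise disjoint.

\smallskip
\noindent\emph{The blocked points.}
Fix $x$. By the marking theorem,
$\|\sum_\xi\eps_\xi Y_\xi\|_p=\cP(\lambda\nu_j)$, which is finite.
Divide $\Xi$ into $\Xi_1$ and $\Xi_2$ by independent fair coins. Let
$\zeta_\xi=1$ if $\xi\in\Xi_1$ and some point of $\Xi_2$ blocks $\xi$,
and let $\zeta_\xi=0$ otherwise. For a blocked point, the average of
$\zeta_\xi$ over the coins is at least $1/4$. The contraction principle
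and Jensen's inequality give
\[
 \Bigl\|\sum_{\xi\text{ blocked}}\eps_\xi Y_\xi\Bigr\|_p
 \leq4\Bigl\|\sum_{\xi\in\Xi_1}\eps_\xi\zeta_\xi Y_\xi\Bigr\|_p.
\]
The processes $\Xi_1$ and $\Xi_2$ are independent. For each $c$, a given
time belongs to at most one interval $[\tau_{i-1}^c,\tau_i^c)$. Hence,
given $\Xi_1$ and its vectors, $\zeta_\xi=1$ has probability at most
$\lambda$. By Lemma~\ref{lem:cotype}, the right side is at most
$C\lambda^{1/q}\cP(\lambda\nu_j)$. Choose $\lambda$ so that
$C\lambda^{1/q}\leq1/2$. Then, for every $x$,
\begin{equation}\label{eq:free}
 \cP(\lambda\nu_j)\leq2\Bigl\|\sum_{\xi\text{ free}}\eps_\xi Y_\xi\Bigr\|_p.
\end{equation}

\smallskip
\noindent\emph{The free points.}
Now fix $\Xi$ and let $x$ vary. List the free intervals in order as
$[\alpha_l,\beta_l)$, with labels $(c_l,i_l)$. Complete the list to
length $n$ with $\alpha_l=\beta_l=n$ and zero vectors. The event that a
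given point is free and that its interval begins at $u$ belongs to
$\cF_u$. Therefore
$\alpha_1\leq\beta_1\leq\alpha_2\leq\cdots$ is a chain, and $(c_l,i_l)$
is $\cF_{\alpha_l}$-measurable.

Let $Y_l$ be the vector of the $l$-th free point, and put
$V_l=V_{i_l}^{c_l}$. Without changing the joint law, we may generate
$Y_l$ from the $\cF_{\beta_l}$-measurable probability
$\kappa_{i_l}^{c_l,j}$ and a new independent uniform variable $U_l$. Let
$\cG_l$ be generated by $\cF_{\alpha_{l+1}}$ and $U_1,\dots,U_l$, where
$\alpha_{n+1}=n$. Both $Y_l$ and $V_l$ are $\cG_l$-measurable, and
\eqref{eq:kappa} says that, away from zero,
\[
 \Law(Y_l\mid\cG_{l-1})\leq2^{-j}\Law(V_l\mid\cG_{l-1}).
\]
Lemma~\ref{lem:decoupling}, \eqref{eq:scaling}, and
Lemma~\ref{lem:selection} now give
\[
 \Bigl\|\sum_l\eps_lY_l\Bigr\|_p
 \leq C2^{-j/q}\Bigl\|\sum_l\eps_lV_l\Bigr\|_p
 \leq C2^{-j/q}\|f\|_p.
\]
The bound is uniform in $\Xi$. With \eqref{eq:free} and Fubini's
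theorem, it proves \eqref{eq:onej}.
\end{proof}

\section{Scalar majorants}\label{sec:5}

Fix $f:\Omega\to X$ and $g:\Omega\to X^*$. The results of
Section~\ref{sec:4} apply to $g$ with the exponent $p'$.

\subsection{Pairs of increments}

\begin{proposition}\label{prop:pair}
There is a gauge $\phi$ with $\|\phi\|_*\leq C\|f\|_p\|g\|_{p'}$ such
that
\begin{equation}\label{eq:pair}
 |\langle f_{t'}(y)-f_Q,\,g_t(x)-g_Q\rangle|
 \leq\phi(s,t)(x)+\phi(s,t')(y)
\end{equation}
whenever $Q$ has generation $s$, $x,y\in Q$, and $t,t'\geq s$.
\end{proposition}

\begin{proof}
Below, $P$ and $P'$ are proper dyadic subcubes of $Q$ of generation at
most $n$. Put
\[
 \Phi(Q,P,P')=|\langle f_{P'}-f_Q,\,g_P-g_Q\rangle|.
\]
To a chain with selections $s_i\leq t_i$, associate the array
\begin{equation}\label{eq:mu}
 \mu(Q,P)=\sum_i\PP\{x:Q_{s_i}(x)=Q,\ Q_{t_i}(x)=P\}.
\end{equation}
At each point, a pair $s<t$ is selected at most once. The entries are
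therefore multiples of $2^{-dn}$ in $[0,1]$, and there are finitely many
such arrays. Let $\cM$ be their convex hull.

Let $\mu\in\cM$, and suppose that $\pi\geq0$ satisfies
\begin{equation}\label{eq:marginals}
 \sum_{P'}\bigl(\pi(Q,P,P')+\pi(Q,P',P)\bigr)\leq\mu(Q,P)
 \qquad\text{for all }(Q,P).
\end{equation}
We claim that
\begin{equation}\label{eq:primal}
 \sum_{Q,P,P'}\pi(Q,P,P')\Phi(Q,P,P')\leq C\|f\|_p\|g\|_{p'}.
\end{equation}
Fix $x$. On the triples with $Q\ni x$, take a Poisson process with
intensity $\pi(Q,P,P')/\PP(Q)$. Form the signed sum of the vectors
$f_{P'}-f_Q$ and the signed sum of the vectors $g_P-g_Q$, with the same
points and signs. Multiply the first vectors by unimodular constants so
that each pairing equals $\Phi$. The expected pairing of the two sums is
the left side of the next display. H\"older's inequality, the
contraction principle, and \eqref{eq:marginals} give
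\[
 \sum_{Q\ni x}\sum_{P,P'}\frac{\pi(Q,P,P')}{\PP(Q)}\Phi(Q,P,P')
 \leq2\,\cP(\nu_x^f)\,\cP(\nu_x^g),
 \qquad
 \nu_x^h:=\sum_{Q\ni x}\sum_P\frac{\mu(Q,P)}{\PP(Q)}\delta_{h_P-h_Q}.
\]
The second Poisson norm is taken in $L^{p'}(X^*)$. The measures $\nu^f$
and $\nu^g$ have the form \eqref{eq:nu}, with $r_i^c=s_i^c$. Integration
in $x$ and Proposition~\ref{prop:mixture} prove \eqref{eq:primal}.

Let $\mathcal C$ be the compact convex set of arrays $\varphi$ such that
\[
 0\leq\varphi\leq\max\Phi,
 \qquad
 \Phi(Q,P,P')\leq\varphi(Q,P)+\varphi(Q,P').
\]
By linear programming duality, the maximum of the left side of
\eqref{eq:primal} under \eqref{eq:marginals} equals
$\min_{\varphi\in\mathcal C}\sum\mu\varphi$. The upper bound on
$\varphi$ does not change this minimum. The minimax theorem now gives
\[
 \min_{\varphi\in\mathcal C}\ \max_{\mu\in\cM}\sum\mu\varphi
 =\max_{\mu\in\cM}\ \min_{\varphi\in\mathcal C}\sum\mu\varphi
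 \leq C\|f\|_p\|g\|_{p'}.
\]
Take a minimizer $\varphi$, and for $a<b$ put
\[
 \phi(a,b)(x)=\max_{a\leq s<t\leq b}\varphi(Q_s(x),Q_t(x)).
\]
This gauge satisfies \eqref{eq:pair}. Given a chain, choose maximizing
times $s_i\leq t_i$ in $[\tau_{i-1},\tau_i]$, one pair for each atom of
$\cF_{\tau_i}$. Then $\E\sum_i\phi(\tau_{i-1},\tau_i)=\sum\mu\varphi$
for the array \eqref{eq:mu}. This bounds $\|\phi\|_*$.
\end{proof}

\subsection{Iterated sums}

Put
\[
 I(s,t)=\sum_{s\leq u<t}\langle f_u-f_s,\,g_{u+1}-g_u\rangle.
\]
For fixed $s$, this is a scalar martingale in $t\geq s$.

\begin{proposition}\label{prop:iterated}
The gauge $\phi(a,b)=\max_{a\leq s\leq t\leq b}|I(s,t)|$ satisfies
$\|\phi\|_*\leq C\|f\|_p\|g\|_{p'}$.
\end{proposition}

\begin{proof}
Fix a chain, and choose maximizing selections $s_i\leq t_i$. We have
\[
 I(s_i,t_i)=I(\tau_{i-1},t_i)-I(\tau_{i-1},s_i)
 -\langle f_{s_i}-f_{\tau_{i-1}},\,g_{t_i}-g_{s_i}\rangle.
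\]
Random signs and the contraction principle give the general inequality
\begin{equation}\label{eq:signs}
 \E\sum_i|\langle v_i,v_i^*\rangle|
 \leq2\Bigl\|\sum_i\eps_iv_i\Bigr\|_p\Bigl\|\sum_i\eps_iv_i^*\Bigr\|_{p'}.
\end{equation}
The third terms are therefore controlled by Lemma~\ref{lem:selection}.

For the other terms, put $F_u=f_u-f_{\tau_{i-1}}$ when
$\tau_{i-1}\leq u<\tau_i$, and $F_u=0$ if there is no such $i$. Davis's
inequality \cite{Davis} bounds the $L^1$ norm of the maximal function of
a scalar martingale by that of its square function. Thus it remains to
estimate
\[
 \Gamma=\E\sum_i\Bigl(\sum_{\tau_{i-1}\leq u<\tau_i}
 |\langle F_u,g_{u+1}-g_u\rangle|^2\Bigr)^{1/2}
 =\E\sum_{i,u}h_{i,u}\langle F_u,g_{u+1}-g_u\rangle.
\]
Here $\sum_u|h_{i,u}|^2\leq1$, and $h_{i,u}=0$ unless
$\tau_{i-1}\leq u<\tau_i$. Put $w_{i,u}=\E_u|h_{i,u}|^2$ and
$w_u=\sum_iw_{i,u}\leq1$. We may replace $h_{i,u}$ by $\E_{u+1}h_{i,u}$,
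whose modulus is at most $(2^dw_{i,u})^{1/2}$. By \eqref{eq:signs} and
the UMD property of $X^*$,
\[
 \Gamma\leq C\Bigl\|\sum_u\eps_uw_u^{1/2}F_u\Bigr\|_p\|g\|_{p'}.
\]

Cut each $[\tau_{i-1},\tau_i)$ into consecutive pieces, making a cut
after time $u$ as soon as the weights $w$ in the current piece add up to
at least $2$. The endpoints of all the pieces form a chain $(\rho_l)$,
and each piece has weight at most $3$. On a nonempty piece
$[\rho_{l-1},\rho_l)\subset[\tau_{i-1},\tau_i)$, we have
\[
 F_u=\E_u(e_l+v_l),\qquad
 e_l=f_{\rho_l}-f_{\rho_{l-1}},\qquad
 v_l=f_{\rho_{l-1}}-f_{\tau_{i-1}}.
\]
Put $v_l=0$ for empty pieces. The factor
$w_u^{1/2}\one_{\{\rho_{l-1}\leq u<\rho_l\}}$ is $\cF_u$-measurable, so
\eqref{eq:Stein} removes $\E_u$. For fixed $x$, the sums
$\sum_{\rho_{l-1}\leq u<\rho_l}\eps_uw_u^{1/2}$ are independent and
symmetric. They are bounded in $L^q$ by Khintchine's inequality.
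Lemma~\ref{lem:cotype} yields
\[
 \Bigl\|\sum_u\eps_uw_u^{1/2}F_u\Bigr\|_p
 \leq C\Bigl\|\sum_l\eps_le_l\Bigr\|_p+C\Bigl\|\sum_l\eps_lv_l\Bigr\|_p.
\]
The first term is at most $C\|f\|_p$.

For the second, let $\widetilde s_i$ be the left endpoint of the last
piece of $[\tau_{i-1},\tau_i)$, or $\tau_i$ if this interval is empty.
This is a selection. Since $\E_u\sum_{v\geq u}w_{i,v}\leq1$, a piece
which begins at $u$ is the last one with conditional probability at
least $1/2$. Hence $\sum_l\delta_{v_l}\leq2\nu$, where $\nu$ is the
measure \eqref{eq:nu} for the single chain $(\tau_i)$, the location
$\widetilde s_i$, and the increment
$V_i=f_{\widetilde s_i}-f_{\tau_{i-1}}$. For fixed $x$,
Lemma~\ref{lem:decoupling} applied to constant vectors gives
$\|\sum_l\eps_lv_l\|_p\leq C\cP(\nu)$. Proposition~\ref{prop:mixture}
completes the estimate.
\end{proof}

\section{Comparison with a standard kernel}\label{sec:6}

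\subsection{The dyadic error}

Fix a dyadic grid in $\R^d$. Write
$\Delta_Pf=\sum_{P'}(f_{P'}-f_P)\one_{P'}$, where $P'$ runs over the
children of $P$. A step function is a finite linear combination of
indicators of dyadic cubes.

Let $K_Q\in L^1(Q\times Q)$, extended by zero, be given for cubes $Q$ in
finitely many generations. Put $K_Q=0$ for all other cubes. Assume that,
for every dyadic $P$ and almost every $x,x'\in P$,
\begin{equation}\label{eq:dyadicH}
 \sum_{Q\supseteq P}\int
 \bigl(|K_Q(x,y)-K_Q(x',y)|+|K_Q(y,x)-K_Q(y,x')|\bigr)\,dy\leq A.
\end{equation}
Put
\[
 \alpha_Q(x)=\int K_Q(x,y)\,dy,\qquad
 \beta_Q(y)=\int K_Q(x,y)\,dx,\qquad
 \gamma_Q=\frac1{|Q|}\iint K_Q.
\]
For step functions $f$ and $g$ with values in $X$ and $X^*$, define
\begin{equation}\label{eq:Lambda}
 \begin{split}
 \Lambda_Q(f,g)={}&\iint K_Q(x,y)\langle f(y),g(x)\rangle\,dy\,dx
 -\gamma_Q|Q|\langle f_Q,g_Q\rangle\\
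 &-\sum_{P\subseteq Q}\int\alpha_Q\langle f_P,\Delta_Pg\rangle
 -\sum_{P\subseteq Q}\int\beta_Q\langle\Delta_Pf,g_P\rangle.
 \end{split}
\end{equation}

\begin{proposition}\label{prop:dyadic}
Under \eqref{eq:dyadicH},
$\sum_Q|\Lambda_Q(f,g)|\leq CA\|f\|_{L^p(X)}\|g\|_{L^{p'}(X^*)}$.
\end{proposition}

\begin{proof}
We may take $A=1$. The form $\Lambda_Q$ involves only the values of $f$
and $g$ on $Q$. By H\"older's inequality, it suffices to treat the cubes
inside one cube of the largest size, with $f$ and $g$ supported there.
Let $\Omega$ be the parent of that cube. After a dilation, $|\Omega|=1$.
Choose $n$ so large that $f$ and $g$ are $\cF_n$-measurable and that all
the cubes with $K_Q\neq0$ have generation at most $n$. Average each
$K_Q$ over products of cubes of generation $n$. This changes neither
$\Lambda_Q(f,g)$ nor the validity of \eqref{eq:dyadicH}. The functions
\[
 k_s(x)=K_{Q_s(x)}(x,\cdot),\qquad k_s'(y)=K_{Q_s(y)}(\cdot,y)
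\]
take values in a finite-dimensional subspace of $L^1(\Omega)$, and both
families satisfy \eqref{eq:pathH}.

Let $I'$ be defined as $I$, with $f$ and $g$ interchanged. Add the gauge
from Proposition~\ref{prop:pair} to the gauges for $I$ and $I'$ from
Proposition~\ref{prop:iterated}. Lemma~\ref{lem:regular} gives a regular
gauge $\phi$ which dominates all three, with
$\|\phi\|_*\leq C\|f\|_p\|g\|_{p'}$.

Let $Q$ have generation $s$. On $Q$, we have
$g-g_Q=\sum_{P\subseteq Q}\Delta_Pg$, and likewise for $f$. Expanding
the first integral in \eqref{eq:Lambda} around $f_Q$ and $g_Q$ gives
\begin{equation}\label{eq:three}
 \Lambda_Q(f,g)=\iint K_Q(x,y)\langle f(y)-f_Q,g(x)-g_Q\rangle\,dy\,dx
 -\int_Q\alpha_QI(s,n)-\int_Q\beta_QI'(s,n).
\end{equation}
Write $\sigma_j=\sigma(s,j)$, as in \eqref{eq:sigma}, and put
\[
 O_{Q,j}=\int_Q\bigl(\|k_s-\E_{\sigma_j}k_s\|_{L^1}
 +\|k_s'-\E_{\sigma_j}k_s'\|_{L^1}\bigr).
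\]

For $x,y\in Q$, let
$\Phi_{j,l}(x,y)=\langle f_{\sigma_l}(y)-f_Q,\,g_{\sigma_j}(x)-g_Q\rangle$.
By \eqref{eq:pair}, $|\Phi_{j,l}|\leq2^j+2^l$. Since $\sigma_j=n$ for
large $j$,
\[
 \langle f(y)-f_Q,g(x)-g_Q\rangle
 =\sum_{j\in\Z}\bigl[(\Phi_{j+1,j+1}-\Phi_{j,j+1})
 +(\Phi_{j,j+1}-\Phi_{j,j})\bigr](x,y).
\]
Both differences are bounded by $7\cdot2^j$. The first has conditional
expectation zero in $x$ given $\cF_{\sigma_j}$. In its integral against
$K_Q$, we may therefore replace $k_s$ by $k_s-\E_{\sigma_j}k_s$. The
second has the same property in $y$. Thus the first term in
\eqref{eq:three} has modulus at most $7\sum_j2^jO_{Q,j}$.

Similarly, $I(s,n)=\sum_j[I(s,\sigma_{j+1})-I(s,\sigma_j)]$. The $j$-th
term is bounded by $3\cdot2^j$ and has conditional expectation zero
given $\cF_{\sigma_j}$. On $Q$, we have
$|\alpha_Q-\E_{\sigma_j}\alpha_Q|\leq\|k_s-\E_{\sigma_j}k_s\|_{L^1}$.
The same applies to $I'$ and $\beta_Q$. Altogether,
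\[
 |\Lambda_Q(f,g)|\leq10\sum_j2^jO_{Q,j}.
\]
Sum over $Q$, and apply Proposition~\ref{prop:scalar} to $(k_s)$ and to
$(k_s')$.
\end{proof}

\subsection{Averaging over grids}

We now use random dyadic grids, a device of Nazarov, Treil and Volberg
\cite{NTV}. Here their purpose is to make the remaining kernel smooth.

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Choose a smooth $\psi\geq0$, supported in $\{1/8\leq|z|\leq1/2\}$, with
$\sum_{j\in\Z}\psi(2^{-j}z)=1$ for $z\neq0$. The function
\[
 \eta(z)=\psi(z)\prod_{i=1}^d(1-|z_i|)^{-1},
\]
taken to be zero off the support of $\psi$, is bounded and Lipschitz.
Fix $m\geq1$. Translate the standard grid by a point $\omega$ chosen
uniformly in $[0,2^m)^d$. For a cube $Q$ of this grid with side length
$2^{-m}\leq\ell(Q)\leq2^m$, put
\[
 K_Q(x,y)=\one_Q(x)\one_Q(y)\,\eta\Bigl(\frac{x-y}{\ell(Q)}\Bigr)K(x,y).
\]
For $j\leq m$, the points $x$ and $y$ lie in the same cube of side $2^j$
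with probability $\prod_i(1-2^{-j}|x_i-y_i|)_+$. Hence
\begin{equation}\label{eq:average}
 \E_\omega\sum_QK_Q(x,y)=K(x,y)\sum_{|j|\leq m}\psi(2^{-j}(x-y)).
\end{equation}

We check \eqref{eq:dyadicH} with the constant $C_dA$. Let $x,x'\in P$.
The boundedly many $Q\supseteq P$ with $\ell(Q)\leq32\sqrt d\,\ell(P)$
are covered by \eqref{eq:size}. For a larger $Q$ and $y\in Q$,
\[
 |K_Q(x,y)-K_Q(x',y)|
 \leq|K(x,y)-K(x',y)|\,\eta\Bigl(\frac{x-y}{\ell(Q)}\Bigr)
 +C\frac{\ell(P)}{\ell(Q)}|K(x',y)|
 \one_{\{\ell(Q)/16\leq|x'-y|\leq\ell(Q)\}}.
\]
The first terms are supported in $\{|x-y|\geq2|x-x'|\}$, with bounded
overlap, so \eqref{eq:H} controls their sum. By \eqref{eq:size}, the
integrals of the second terms are dominated by a geometric series. The
transposed kernels are treated in the same way.

By Proposition~\ref{prop:dyadic}, the scalar form $\sum_Q\Lambda_Q$
defines a bounded operator $S_m^\omega$ on $L^2$, whose extension to
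$L^p(X)$ has norm at most $C_{d,p,X}A$. By \eqref{eq:Lambda}, its kernel
is $\sum_QK_Q-\sum_{j\leq m}L_j^\omega$, where
\[
 L_j^\omega(x,y)=\sum_{\ell(P)=2^j}\frac{\one_P(x)\one_P(y)}{|P|}
 \Bigl(\gamma_P+\sum_{Q\supseteq P}
 \bigl(\Delta_P\alpha_Q(x)+\Delta_P\beta_Q(y)\bigr)\Bigr).
\]
This is immediate for step functions with separated supports. It follows
for test functions with disjoint supports by taking their dyadic
averages. The same approximation shows that
$\langle S_m^\omega f,g\rangle$ is measurable in $\omega$ for
$f,g\in L^2$.

By \eqref{eq:size} and \eqref{eq:dyadicH}, the expression in
parentheses is bounded by $CA$. Thus $|L_j^\omega|\leq CA2^{-jd}$, and
$L_j^\omega(x,y)=0$ when $|x-y|>\sqrt d\,2^j$. In each variable,
$L_j^\omega$ is constant on the cubes of side $2^{j-1}$. Two points
$x,x'$ lie in different cubes of this size with probability at most
$C2^{-j}|x-x'|$. Consequently, $L^{(m)}=\E_\omega\sum_{j\leq m}L_j^\omega$
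satisfies $|L^{(m)}(x,y)|\leq CA|x-y|^{-d}$ and, for $|x-y|\geq2|x-x'|$,
\[
 |L^{(m)}(x,y)-L^{(m)}(x',y)|
 \leq CA\sum_{2\sqrt d\,2^j\geq|x-y|}2^{-jd}\,\frac{|x-x'|}{2^j}
 \leq CA\frac{|x-x'|}{|x-y|^{d+1}}.
\]
The second variable is symmetric. Hence $L^{(m)}$ is a standard kernel
with constant $C_dA$.

Put $S_m=\E_\omega S_m^\omega$. Along a subsequence, $S_m$ converges to
an operator $S$ in the weak operator topology of $L^2$. By the
Arzel\`a--Ascoli theorem, we may also assume that $L^{(m)}$ converges
locally uniformly off the diagonal to a standard kernel $L$. By
\eqref{eq:average}, $S$ has kernel $K-L$. The estimate
\[
 |\langle S_mf,g\rangle|\leq C_{d,p,X}A\|f\|_{L^p(X)}\|g\|_{L^{p'}(X^*)},
 \qquad f\in C_c^\infty\otimes X,\quad g\in C_c^\infty\otimes X^*,
\]
involves finitely many scalar pairings, and so passes to the limit. The
construction of $S$ does not depend on $X$ or $p$.
\end{proof}

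\section{Proof of the main theorem}\label{sec:7}

Three known results are needed. First, an operator with a H\"ormander
kernel which is bounded on one space $L^{p_0}(X)$, $1<p_0<\infty$, is
bounded on all of them, is of weak type $(1,1)$, and maps $L^\infty(X)$
to $\BMO(X)$. The bounds are linear in its norm and $[K]_H$; see
\cite{BCP} and \cite[Chapter~11]{HNVW3}. Second, an operator with a
standard kernel which satisfies condition (3) is bounded on $L^2$
\cite{DavidJourne}. Third, an $L^2$-bounded operator with a standard
kernel is bounded on $L^p(X)$ for every UMD space $X$ and $1<p<\infty$;
see \cite{Figiel} and \cite[Chapter~12]{HNVW3}. In the last two results,
the norm is at most a constant times the sum of the constants in the
hypotheses.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If (1) holds, restriction to a one-dimensional subspace shows that $T$
is bounded on scalar $L^p$. The first result above gives the
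implications from (1) to (2) and from (2) to (3), with the corresponding
inequalities in \eqref{eq:main}. Assume (3), and put
\[
 A=[K]_H+\|T\|_{\mathrm{WB}}+\|T1\|_{\BMO}+\|T^t1\|_{\BMO}.
\]

\medskip
\noindent\emph{Step 1: the size condition.}
Let $B$ and $B'$ be balls of radius $r$ whose centers are between $6r$
and $20r$ apart. Let $\chi$ and $\chi'$ be translated dilates of a fixed
nonnegative bump, supported in $B$ and $B'$, with integral one. Put
$h(y)=\int K(x,y)\chi(x)\,dx$ for $y\in B'$. Weak boundedness gives
\[
 \Bigl|\int h\chi'\Bigr|=|\langle T\chi',\chi\rangle|\leq CAr^{-d}.
\]
By \eqref{eq:H} in the second variable,
$|h(y)-h(y')|\leq A\|\chi\|_\infty$ for almost all $y,y'\in B'$. Thus
$|h|\leq CAr^{-d}$ almost everywhere on $B'$. By \eqref{eq:H} in the
first variable, $\int_{B'}|K(x,y)-h(y)|\,dy\leq A$ for almost every
$x\in B$. Hence $\int_{B'}|K(x,y)|\,dy\leq CA$. Boundedly many balls
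$B'$ cover the annuli $\{8r\leq|x-y|\leq16r\}$, $x\in B$. The same
argument applies to $T^t$. This proves \eqref{eq:size} with the constant
$CA$.

\medskip
\noindent\emph{Step 2: transfer of the hypotheses.}
Let $S$ and $L$ be given by Theorem~\ref{thm:comparison}. The operator
$S$ is bounded on $L^2$, and $K-L$ is a H\"ormander kernel. Therefore
\[
 \|S\|_{\mathrm{WB}}+\|S1\|_{\BMO}+\|S^t1\|_{\BMO}\leq CA.
\]
It follows that $T-S$ satisfies (3) with constants at most $CA$.

\medskip
\noindent\emph{Step 3: the standard kernel.}
The operator $T-S$ has the standard kernel $L$. By the theorems of
David--Journ\'e and Figiel, its norm on $L^p(X)$ is at most $CA$. Adding
$S$ gives $\|T\|_{L^p(X)\to L^p(X)}\leq CA$. This proves (1) and
completes \eqref{eq:main}.
\end{proof}

\section{Convolution operators}\label{sec:8}

The hypotheses below are the classical sufficient conditions for scalar
functions.

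\begin{corollary}\label{cor:convolution}
Let $k\in L^1_{\mathrm{loc}}(\R^d\setminus\{0\})$. Suppose that, for
$h\neq0$ and $0<r<R$,
\[
 \int_{|x|\geq2|h|}|k(x-h)-k(x)|\,dx\leq A,\qquad
 \int_{r<|x|<2r}|k|\leq A,\qquad
 \Bigl|\int_{r<|x|<R}k\Bigr|\leq A.
\]
Put $k_{r,R}=k\one_{\{r<|x|<R\}}$. For every UMD space $X$ and
$1<p<\infty$,
\[
 \|k_{r,R}*f\|_{L^p(X)}\leq C_{d,p,X}A\|f\|_{L^p(X)},
 \qquad
 \|k_{r,R}*f\|_{L^{1,\infty}(X)}\leq C_{d,X}A\|f\|_{L^1(X)}.
\]
\end{corollary}

\begin{proof}
The kernels $k_{r,R}(x-y)$ satisfy \eqref{eq:H} with the constant
$C_dA$, and $\|\widehat{k_{r,R}}\|_\infty\leq C_dA$; see \cite{BCP} or
\cite[Chapter~5]{Grafakos}. Theorem~\ref{thm:main} gives the strong type
estimate. The weak type estimate follows from the first result quoted in
Section~\ref{sec:7}.
\end{proof}

\begin{remark}\label{rem:example}
Theorem~\ref{thm:main} applies to kernels with no scale-invariant
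modulus of continuity, even in the mean. Let $r_j=2^{j^2}$, let
$0\neq\psi\in C_c^\infty(1,2)$, and define on $\R$
\[
 k=\sum_{j\geq1}k_j,\qquad
 k_j(x)=\frac1{r_{j+1}}\,\psi\Bigl(\frac x{r_{j+1}}\Bigr)e^{ix/r_j}.
\]
We have $\|k_j(\cdot-h)-k_j\|_1\leq C\min\{1,|h|/r_j\}$. This difference
vanishes on $\{|x|\geq2|h|\}$ when $|h|\geq2r_{j+1}$, and at most two
indices satisfy $r_j\leq|h|<2r_{j+1}$. Thus \eqref{eq:H} holds. Also,
$\widehat{k_j}(\xi)=\widehat\psi(r_{j+1}(\xi-r_j^{-1}))$. For each
$\xi$, this is $O(r_j/r_{j+1})$ for all but at most one $j$. Hence
convolution with $k$ is bounded on $L^2$, and therefore on $L^p(X)$ for
every UMD space $X$.

On the other hand, $\|k_j(\cdot-\pi r_j)-k_j\|_1\to2\|\psi\|_1$,
although $k_j$ is supported where $|x|\approx r_{j+1}$ and
$r_j/r_{j+1}\to0$. So \eqref{eq:logDini} fails for every $\alpha\geq0$,
and so does its $L^1$ analogue.
\end{remark}

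\end{document}
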